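\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[T1]{fontenc}

\newtheorem{main}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\mero}{\dashrightarrow}
\newcommand{\ddc}{i\partial\bar\partial}
\newcommand{\mean}[1]{\langle #1\rangle_r}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\title[The core and the universal cover]{The universal cover of a compact K\"ahler manifold determines its core}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Campana's core of a compact K\"ahler manifold is determined by the universal cover, and is functorial for non-degenerate meromorphic maps defined on this cover. In particular, being special depends only on the universal cover, which answers a question of Campana and Claudon. We deduce that the universal cover also determines the Kodaira dimension and the Iitaka fibration. The proof combines the recent abelianity theorem of OpenAI with Liouville theorems on abelian coverings.
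\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A compact K\"ahler manifold $X$ is \emph{special} if no line bundle $L\subset\Omega^p_X$ with $p>0$ has Kodaira dimension $p$. Campana \cite{C04} attaches to every $X$ its \emph{core} $c_X:X\mero C(X)$. This fibration has special general fibres, and its orbifold base is of general type. It is constant exactly when $X$ is special, and bimeromorphic exactly when $X$ is of general type.

Let $X$ and $Y$ be compact K\"ahler manifolds with isomorphic universal covers $\widetilde X\simeq\widetilde Y$. We consider the following questions.
\begin{enumerate}[(i)]
\item If $X$ is special, is $Y$ special?
\item More generally, do the cores of $X$ and $Y$ lift to the same foliation?
\item Is $\kappa(X)=\kappa(Y)$, and do the Iitaka fibrations lift to the same foliation?
\end{enumerate}
The isomorphism need not be compatible with the deck groups, and it need not be a quasi-isometry.

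Question (i) is \cite[Question 4.1]{CC16}. Campana and Claudon answer it when both manifolds are projective and $\pi_1(X)$ is virtually abelian \cite[Theorem 4.2]{CC16}. Virtual abelianity has since been proved for all special manifolds in the preprint \cite{OAI}, which also deduces the bimeromorphic form of Iitaka's conjecture on compact K\"ahler quotients of $\CC^n$. At the other extreme, Tsuji \cite{T96} proved that being of general type depends only on the universal cover. Choblet \cite{Ch} has recently treated K\"ahler threefolds of Kodaira dimension zero.

We answer the three questions in every dimension. For the core, no isomorphism is needed. Call a meromorphic map \emph{non-degenerate} if its generic rank is the dimension of its target. The \emph{leaves} of a fibration of $X$, in a covering of $X$, are the components of the preimages of its general fibres.

\begin{main}\label{A}
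Let $X$ and $Y$ be compact K\"ahler manifolds, and let $\varphi:\widetilde X\mero Y$ be a non-degenerate meromorphic map. Then $c_Y\circ\varphi$ is constant along the leaves of $c_X$. In particular $\dim C(Y)\le\dim C(X)$, and $Y$ is special if $X$ is.
\end{main}

\begin{main}\label{B}
Let $X$ and $Y$ be compact K\"ahler manifolds, and let $\varphi:\widetilde X\mero\widetilde Y$ be bimeromorphic.
\begin{enumerate}
\item The map $\varphi$ identifies the foliations defined by $c_X$ and $c_Y$. In particular, $X$ is special if and only if $Y$ is.
\item We have $\kappa(X)=\kappa(Y)$. If this number is non-negative, $\varphi$ identifies the foliations defined by the Iitaka fibrations.
\end{enumerate}
\end{main}

When $X$ is a torus, Theorem \ref{A} is a case of Campana's orbifold version \cite[\S 8]{C04} of the Kobayashi--Ochiai theorem \cite{KO75}.

The abelianity theorem of \cite{OAI} is our only input that is still a preprint. It is not needed when the fundamental groups are linear, or when the fibres of the cores have dimension at most three (Remark \ref{dep}).

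\medskip
\noindent\emph{Conventions.} Manifolds are connected. The graph of a meromorphic map is a proper modification of its source. For a bimeromorphic map, it is also a proper modification of the target. Holomorphic covariant tensors pull back to holomorphic tensors under meromorphic maps. A fibration is a dominant meromorphic map of compact manifolds with connected general fibre. ``General'' means outside a countable union of proper analytic subsets. A tensor on a covering of a compact manifold is \emph{bounded} if it is so for a lifted Hermitian metric. This property persists on modifications and on further coverings. The known results (C1)--(C4) and (D1)--(D3) are stated in the appendix.

\section{Fibrations over a torus}

If $\alpha:X\to A=V/\Lambda$ is a fibration onto a complex torus, we put $X_\alpha:=X\times_AV$. This is a Galois covering of $X$ with group $\Lambda$. The map $\tilde\alpha:X_\alpha\to V$ is proper with connected fibres.

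The following theorem of J.~Wang extends results of Kawamata \cite{K81} and Cao--P\u aun \cite{CP17} to K\"ahler manifolds.

\begin{thm}[{\cite[Theorems A and C]{W21}}]\label{wang}
Let $(Z,\Delta)$ be a klt pair, where $Z$ is a compact K\"ahler manifold and $\Delta$ is an effective $\mathbb Q$-divisor.
\begin{enumerate}
\item If $Z\to A$ is a fibration onto a torus with general fibre $P$, then $\kappa(K_Z+\Delta)\ge\kappa(K_P+\Delta|_P)$.
\item If $\kappa(K_Z+\Delta)=0$, the Albanese map of $Z$ is a fibration.
\end{enumerate}
\end{thm}

On a non-compact manifold, we replace Bogomolov sheaves by finite systems of sections.

\begin{defi}
A \emph{Bogomolov system} of rank $k\ge1$ on a manifold $N$ is a family $\tau=(\tau_0,\dots,\tau_l)$ of holomorphic sections of $(\Omega^k_N)^{\otimes m}$, for some $m\geq1$, such that:
\begin{enumerate}
\item $\tau_0\not\equiv0$, and $\tau_j=h_j\tau_0$ with $h_j$ meromorphic;
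\item the map $h_\tau=[1:h_1:\dots:h_l]$ has generic rank $k$;
\item at a generic point, $\tau_0$ lies in the $m$-th power of the line $\Lambda^k\langle dh_1,\dots,dh_l\rangle$.
\end{enumerate}
\end{defi}

A special manifold carries no Bogomolov system. The line $\CC$ carries the unbounded system $(dz,z\,dz)$. Bounded systems restrict to fibres, as follows.

\begin{lem}\label{res}
Let $f:X\to T$ be a holomorphic fibration, $\pi:N\to X$ a covering, and $\tau$ a bounded Bogomolov system on $N$. If $h_\tau$ is not constant along the leaves of $f$, then for almost every $t\in T$ each component of $\pi^{-1}(X_t)$ carries a bounded Bogomolov system whose map is the restriction of $h_\tau$.
\end{lem}

\begin{proof}
Let $e\ge1$ be the generic rank of $h_\tau$ along the leaves. By the theorems of Sard and Fubini, almost every $t$ has the following property: it is a regular value of $f$, and each component $N_t$ meets the locus where $\tau_0\ne0$ and the ranks $k$ and $e$ are both attained.

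The conormal bundle $W$ of $N_t$ is trivial. Let $\mathcal G\subset\Omega^k_N|_{N_t}$ be the image of $\Lambda^{k-e}W\otimes\Omega^e_N|_{N_t}$. This subbundle has the quotient $\Lambda^{k-e}W\otimes\Omega^e_{N_t}$. At a generic point of $N_t$, the span $S$ of the $dh_j$ meets $W$ in dimension $k-e$. Hence $\Lambda^kS$ lies in $\mathcal G$, and it maps isomorphically onto $\Lambda^{k-e}(S\cap W)\otimes\Lambda^e(S|_{N_t})$.

The $\tau_j$ therefore give bounded sections of $(\Lambda^{k-e}W)^{\otimes m}\otimes(\Omega^e_{N_t})^{\otimes m}$. It remains to apply to the first factor a constant linear form that does not annihilate $\tau_0$ identically.
\end{proof}

The main step towards Theorem \ref{A} is the following Liouville theorem.

\begin{thm}\label{liou}
Let $X$ be a special compact K\"ahler manifold. A Galois covering of $X$ with virtually abelian group carries no bounded Bogomolov system.
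\end{thm}

\begin{rem}
The proof of \cite[Theorem 4.2]{CC16} rests on two assertions about the Albanese map of a special projective manifold: that its general fibres are special, and that it has no multiple fibre in codimension one (on the latter, see \cite{C21}). We use neither. We do borrow from \cite{CC16} the idea of studying the Iitaka fibration of the relative core. We apply it repeatedly, and pass to a new neat model each time.
\end{rem}

Two further results are needed for the Kodaira dimension.

\begin{thm}\label{zero}
Let $G$ be a compact K\"ahler manifold with $\kappa(G)=0$, and let $\beta$ be its Albanese map. Any two bounded $m$-canonical forms on $G_\beta$ are linearly dependent.
\end{thm}

\begin{thm}\label{affine}
Let $\Theta=\theta+\ddc\psi$ and $\Theta'=\theta'+\ddc\psi'$ be closed positive $(1,1)$-currents on tori $V/\Lambda$ and $V'/\Lambda'$, where $\theta$ and $\theta'$ have constant coefficients. Let $u:V\to V'$ be a biholomorphism such that $u^*\Theta'=\Theta$. Then the induced map $V\to V'/\ker\theta'$ is affine, and $\psi'\circ u-\psi$ is constant.
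\end{thm}

Theorems \ref{liou}, \ref{zero} and \ref{affine} are proved in Section \ref{proofs}. We first derive Theorems \ref{A} and \ref{B} from them.

\section{Abelianity}

The next statement was conjectured in \cite{C04}, and proved in dimension three in \cite{CC14}.

\begin{thm}[{\cite[Theorem 1.1]{OAI}}]\label{ab}
The fundamental group of a special compact K\"ahler manifold is virtually abelian.
\end{thm}

Modify $X$ so that $c_X$ is holomorphic. A leaf of $c_X$ in $\widetilde X$ is a Galois covering of a special fibre $F$, whose group is the image of $\pi_1(F)$ in $\pi_1(X)$. This group is virtually abelian by Theorem \ref{ab}. Lemma \ref{res} and Theorem \ref{liou} thus give:

\begin{cor}\label{const}
For every bounded Bogomolov system $\tau$ on $\widetilde X$, the map $h_\tau$ is constant along the leaves of $c_X$.
\end{cor}

\begin{rem}\label{dep}
We use Theorem \ref{ab} only through the virtual abelianity of the image of $\pi_1(F)$ in $\pi_1(X)$, and likewise for $Y$. This follows from \cite[Theorem 7.8]{C04} if $\pi_1(X)$ is linear over $\CC$, and from \cite{C04,CC14} if $\dim F\le3$.
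\end{rem}

\section{Universal cover}

\subsection{The core}
The following Schwarz lemma is a variant of the pseudo-volume arguments of \cite{KO75} and \cite[\S8]{C04}.

\begin{prop}\label{schwarz}
Let $Y$ be a non-special compact K\"ahler manifold. There is a Bogomolov system $\sigma$ on $Y$, whose map $h_\sigma$ is bimeromorphically equivalent to $c_Y$, with the following property. For every covering $N$ of a compact manifold and every non-degenerate meromorphic map $\varphi:N\mero Y$, the Bogomolov system $\varphi^*\sigma$ is bounded.
\end{prop}

\begin{proof}
Take a neat model $c:Y\to C$ of the core. Let $k=\dim C$, and let $\Delta=\sum\delta_iD_i$ be the orbifold divisor. Since $K_C+\Delta$ is big, we can write $m(K_C+\Delta)\sim H+E$ with $m$ sufficiently divisible, $H$ very ample and $E$ effective. Multiplying a basis of $H^0(C,H)$ by the equation of $E$ gives meromorphic $m$-canonical forms $s_j$ on $C$. By (C2) the tensors $\sigma_j=c^*s_j$ are holomorphic. They form a Bogomolov system of rank $k$.

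Put $\Psi_0=(\sum|s_j|^2)^{1/m}$. Outside $\Delta\cup E$ we have $\ddc\log\Psi_0=\omega_0$, where $\omega_0$ is a K\"ahler form on $C$. Let $\zeta_i$ be the canonical section of $\cO(D_i)$, measured with a smooth metric. Set
\[
\varepsilon=\min_i(1-\delta_i),\qquad \rho=\eta\sum_i|\zeta_i|^{2\varepsilon},\qquad \Psi=e^\rho\Psi_0 .
\]
For small $\eta>0$ we have, outside $\Delta$,
\[
\omega_0+\ddc\rho\ \ge\ \tfrac12\omega_0+\eta\varepsilon^2\sum_i|\zeta_i|^{2\varepsilon-2}\,\sqrt{-1}\,\nabla\zeta_i\wedge\overline{\nabla\zeta_i}.
\]
As $\Delta$ has normal crossings, the $k$-th power of this form dominates a positive multiple of $\prod|\zeta_i|^{2\varepsilon-2}\omega_0^k$. On the other hand $\Psi=O(\prod|\zeta_i|^{-2\delta_i})\,\omega_0^k$. So there is $a>0$ such that
\begin{equation}\label{curv}
(\ddc\log\Psi)^k\ge a\Psi\qquad\text{outside }\Delta\cup E .
\end{equation}

Let $g$ be a meromorphic map from the unit ball of $\CC^k$ to $Y$ such that $c\circ g$ is non-degenerate. Write $(c\circ g)^*\Psi=v\,dV$. The function $v$ is locally bounded, because the $g^*\sigma_j$ are holomorphic and $\rho$ is bounded. Choose a holomorphic function $b\not\equiv0$ such that $v$ is smooth and positive, and \eqref{curv} applies, wherever $b\neq0$.

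Let $P=(\frac14-|z|^2)^{-k-1}$. For $t>0$, the function $|b|^tv/P$ attains its maximum on $\{|z|<\frac12\}$ at a point where $b\ne0$. At this point $\ddc\log v\le\ddc\log P$, and $(\ddc\log P)^k$ is a constant multiple of $P\,dV$. By \eqref{curv} we get $v\le MP$ at this point, with $M$ independent of $g$ and $t$. Letting $t\to0$ gives $v\le MP$ wherever $b\neq 0$ and $|z|<\frac12$. By continuity, $|g^*\sigma_j|(0)$ is bounded independently of $g$.

Now let $x\in N$ be generic. It is the centre of a coordinate unit ball whose Euclidean metric is uniformly equivalent to the lifted metric. The tensor $\varphi^*\sigma_j(x)$ is a multiple of $\xi^{\otimes m}$ for a decomposable $k$-covector $\xi$. Let $g$ be the restriction of $\varphi$ to the $k$-dimensional ball through $x$ orthogonal to $\ker\xi$. The Euclidean norm of $\varphi^*\sigma_j(x)$ is then $|g^*\sigma_j|(0)$, which is bounded independently of $x$.
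\end{proof}

\begin{proof}[Proof of Theorem \ref{A} and of Theorem \ref{B}(1)]
Theorem \ref{A} is empty if $Y$ is special. Otherwise, apply Corollary \ref{const} to the system $\varphi^*\sigma$ of Proposition \ref{schwarz}. For Theorem \ref{B}(1), apply Theorem \ref{A} to $\varphi$ and to $\varphi^{-1}$, composed with the covering maps.
\end{proof}

\subsection{The Iitaka fibration}
We first treat the leaves of the core.

\begin{prop}\label{spec}
Let $F$ and $F'$ be special compact K\"ahler manifolds, and let $\widehat F$, $\widehat F'$ be Galois coverings with virtually abelian groups. If $\varphi:\widehat F\mero\widehat F'$ is bimeromorphic, then $\kappa(F)=\kappa(F')$. If this number is non-negative, $\varphi$ identifies the foliations defined by the Iitaka fibrations.
\end{prop}

\begin{proof}
\textbf{First step: descent to the Albanese tori.}
Kodaira dimension and Iitaka foliation are unchanged by finite \'etale covers. We may therefore assume that both deck groups are free abelian. By (C1), the Albanese map $\alpha:F\to A=V/\Lambda$ is a fibration. We have $\widehat F=F\times_A\widehat A$, where $\widehat A=V/\Lambda_0$ and $\Lambda/\Lambda_0$ is torsion-free.

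Let $T$ be the largest compact complex subtorus of $\widehat A$. It embeds in $A$, since $\Lambda/\Lambda_0$ is torsion-free. Replacing $A$ and $\widehat A$ by their quotients by $T$ does not change $\widehat F$. After this replacement, $\widehat A$ contains no compact irreducible analytic set of positive dimension, because the differences of points of such a set would generate a compact subtorus. We do the same for $\alpha':F'\to A'=V'/\Lambda'$.

A resolution of the graph of $\varphi$ maps properly, with connected fibres, onto $\widehat A$ and onto $\widehat A'$. Each of these maps contracts the fibres of the other, so $\widehat A\simeq\widehat A'$. This isomorphism lifts to a biholomorphism $u:V\to V'$. By base change we obtain a bimeromorphic map over $u$, which we still write
\[
\varphi:F_\alpha\mero F'_{\alpha'} .
\]

By symmetry, it suffices to assume $\kappa(F')\ge0$ and to prove two things: that $\kappa(F)\ge0$, and that the Iitaka map of $F'$, composed with $\varphi$, is constant along the Iitaka leaves of $F$. Almost all fibres of $\tilde\alpha$ are bimeromorphic to the corresponding fibres of $\tilde\alpha'$, so they have $\kappa\ge0$. Theorem \ref{wang}(1) gives $\kappa(F)\ge0$.

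\step{Second step: pluricanonical forms become bounded.}
Fix $m$ such that $|mK_{F'}|$ defines the Iitaka fibration. Let $J$ be the Jacobian determinant of $u$. For $s\in H^0(F',mK_{F'})$, we claim that the form
\[
t=(J\circ\tilde\alpha)^{-m}\,\varphi^*s
\]
is bounded on $F_\alpha$.

Trivialise $K_A$ and $K_{A'}$. Equip $\cE=\alpha_*(mK_F)$ and $\cE'=\alpha'_*(mK_{F'})$ with their canonical metrics, and lift them to $V$ and $V'$. These metrics are bimeromorphic invariants of the fibres. So $\varphi$ induces an isomorphism $u^*\cE'\simeq\cE$ which is isometric almost everywhere, and which sends $s$ to $t$.

By (D2), the determinants of $\cE$ and $\cE'$ have positive curvature currents $\Theta=\theta+\ddc\psi$ and $\Theta'=\theta'+\ddc\psi'$. We normalise $\psi,\psi'\le0$. We have $u^*\Theta'=\Theta$, so $\psi'\circ u-\psi$ is constant by Theorem \ref{affine}. The function $\|s\|^2e^{\psi'}$ is bounded by (D3). Hence $\|t\|^2e^{\psi}$ is bounded on $V$.

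Let $\omega$ be a K\"ahler form on $F$, let $n=\dim F$, and let $U\subset V$ be a ball of fixed radius. The definition of the canonical metric and (D1) give
\[
\int_{\tilde\alpha^{-1}(U)}|t|^2_\omega\,e^{\psi\circ\tilde\alpha}\,\omega^n\le M\int_U\|t\|^2e^\psi\,dV\le M',
\]
with constants independent of the centre of $U$. Moreover
\[
\log^+|t|^2_\omega\le|t|^2_\omega\,e^{\psi\circ\tilde\alpha}-\psi\circ\tilde\alpha,
\]
and $\psi\circ\alpha$ is integrable on $F$. The integrals of $\log^+|t|^2_\omega$ over the unit balls of $F_\alpha$ are therefore uniformly bounded. Since $\ddc\log|t|^2_\omega$ is bounded below by a multiple of $\omega$, the mean value inequality proves the claim.

\step{Conclusion.}
Modify $F$ so that its Iitaka fibration is holomorphic, and let $G$ be a general fibre. Then $\kappa(G)=0$ and $K_F|_G\simeq K_G$. A component of the preimage of $G$ in $F_\alpha$ is a Galois covering of $G$ with free abelian group, so it is covered by $G_\beta$. By Theorem \ref{zero}, the ratios of the forms $t$ are constant on it. The factor $J^{-m}$ cancels in these ratios, which are thus the pull-backs of the ratios of the forms $s$.
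\end{proof}

\begin{proof}[Proof of Theorem \ref{B}(2)]
Modify $X$ and $Y$ so that their cores are holomorphic. Let $\Sigma$ be a resolution of the graph of $\varphi$. By Theorem \ref{B}(1) and Sard's theorem, the fibres of $\Sigma\to C(X)$ and $\Sigma\to C(Y)$ through almost every point are smooth and have the same connected component through that point. This component is a proper modification of a leaf $\widehat F$ of $c_X$, and also of a leaf $\widehat F'$ of $c_Y$.

By Theorem \ref{ab}, Proposition \ref{spec} applies to these leaves. With (C4) we get
\[
\kappa(X)=\kappa(F)+\dim C(X)=\kappa(F')+\dim C(Y)=\kappa(Y).
\]

Suppose that $\kappa(X)\ge0$. The general Iitaka fibres of $X$ are special by (C1). By Lemma \ref{res}, applied to a Bogomolov system defining $c_X$, the core is constant on them. The Iitaka map of $X$ therefore has rank $\kappa(X)-\dim C(X)=\kappa(F)$ on $F$. There it is given by a subsystem of some $|mK_F|$, so it defines the Iitaka foliation of $F$. The same holds for $Y$. By Proposition \ref{spec}, the two Iitaka foliations agree on almost every leaf of the core. Hence they agree.
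\end{proof}

\begin{ex}
Theorem \ref{A} has no analogue for the Kodaira dimension. An elliptic surface over $\PP^1$ with a section is dominated by $\CC^2$ \cite{BL00}, and it can have Kodaira dimension one.
\end{ex}

\begin{ex}
Both parts of Theorem \ref{B} fail without the K\"ahler hypothesis. An Inoue surface \cite{I74} has Kodaira dimension $-\infty$ and no non-constant meromorphic function. It has the same universal cover as the product of an elliptic curve and a curve of genus two.
\end{ex}

\section{Proofs}\label{proofs}

We use Liouville's theorem in the following form.

\begin{lem}\label{L}
Let $B$ be a complex torus and $S\subsetneq B$ an analytic subset. A holomorphic function on $\widetilde B$ which is bounded over every compact subset of $B\setminus S$ is constant.
\end{lem}

\begin{proof}
Each point of $B$ is the centre of a small affine disc whose boundary misses $S$. The small translates of this disc have their boundaries in a fixed compact subset of $B\setminus S$. By compactness of $B$ and the maximum principle, the function is bounded.
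\end{proof}

\begin{proof}[Proof of Theorem \ref{liou}]
Replace $X$ by a finite \'etale cover, and pull the system back to a larger covering. By (C1), it is then enough to prove the following statement:

\smallskip
\emph{If $X$ is special and $\alpha:X\to A=V/\Lambda$ is any fibration onto a torus, then $N=X_\alpha$ carries no bounded Bogomolov system.}
\smallskip

We use induction on $\dim A$, the case $\dim A=0$ being clear. Suppose that $\dim A>0$ and that $\tau$ is such a system, of rank $k$. Put $h=h_\tau$.

\step{First step: the relative core and its Iitaka fibration.}
Let
\[
X\xrightarrow{\ c\ }Z\xrightarrow{\ f\ }A
\]
be a neat model of the relative core of $\alpha$, and put $\Delta=\Delta(c)$. The general fibres of $c$ are special, and they lift isomorphically to $N$. By Lemma \ref{res}, $h$ is constant on them.

By (C2), (C3) and Lemma \ref{mult}, $K_Z+\Delta$ is big on the general fibre of $f$. So $\kappa(K_Z+\Delta)\ge0$ by Theorem \ref{wang}(1). However, $K_Z+\Delta$ is not big, because $X$ is special and the model is neat. Let $j:Z\mero I$ be the Iitaka fibration of $K_Z+\Delta$; its fibres have positive dimension. By (C2) it does not depend on the neat model, so we may assume that it is holomorphic.

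For general $y\in I$, let $Z_y$ and $X_y$ be the fibres of $j$ and $j\circ c$, and put $\Delta_y=\Delta|_{Z_y}$. Then $\kappa(K_{Z_y}+\Delta_y)=0$, so the Albanese map of $Z_y$ is a fibration by Theorem \ref{wang}(2). The Stein factorisation of $f|_{Z_y}$ therefore has the form
\[
Z_y\xrightarrow{\ v\ }B\longrightarrow A,
\]
where $B$ is a torus which is finite \'etale over a translate of a subtorus of $A$.

The general fibres of $v$ are components of general fibres of $(f,j)$. They cover the general fibres of $f$, so $K_Z+\Delta$ is big on them. By Theorem \ref{wang}(1) they are points. Thus $v$ is bimeromorphic, and $\dim B>0$.

The divisor $D=v_*\Delta_y$ is zero. Indeed, $K_{Z_y}$ is represented by an effective divisor containing every $v$-exceptional divisor. Hence $K_{Z_y}+\Delta_y\ge\varepsilon v^*D$ for small $\varepsilon>0$. But a non-zero effective divisor on a torus has positive Kodaira dimension.

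Consider the fibration $\beta=v\circ c:X_y\to B$. Since $D=0$ and $y$ is general, Lemma \ref{mult}(1) shows that $\beta$ has local sections near every point outside an analytic subset $S\subset B$ of codimension at least two.

\step{Second step: $h$ is constant along the leaves of $j\circ c$.}
The map $\pi_1(B)\to\Lambda$ is injective. So each component $N_y$ of the preimage of $X_y$ in $N$ is isomorphic to $(X_y)_\beta$. Suppose that $h$ is not constant along these leaves. For almost every $y$, Lemma \ref{res} gives a bounded Bogomolov system $\tau'$ on $N_y$, of some rank $e$, whose map is $h|_{N_y}$.

This map is constant on the general fibres of $\tilde\beta$. Over the regular values of $\tilde\beta$, the $\tau'_i$ are therefore sections of the subbundle $\tilde\beta^*(\Omega^e_{\widetilde B})^{\otimes m}$. The fibres are compact and connected, so $\tau'_i=\tilde\beta^*\sigma_i$ there, with $\sigma_i$ holomorphic.

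Pulling $\tau'_i$ back by local sections extends $\sigma_i$ over $B\setminus S$. Hartogs' theorem extends it to all of $\widetilde B$. A compact subset of $B\setminus S$ is covered by finitely many local sections of $\beta$, so $\sigma_i$ is bounded over it. By Lemma \ref{L}, the $\sigma_i$ have constant coefficients. Then $h|_{N_y}$ is constant, a contradiction.

\step{Third step: descent.}
Let $\Lambda_0\subset\Lambda$ be the image of $\pi_1(X_y)$. It does not depend on the regular value $y$ of $j\circ c$. It equals $\pi_1(B)$, so it is a lattice in a complex subspace $V_0\ne0$ of $V$. It preserves each $N_y$.

By the second step, the restriction of $\tau_i$ to $N_y$ is a section of the trivial subbundle with fibre $(\Lambda^kT_y^*I)^{\otimes m}$. Its coefficients are bounded holomorphic functions on $N_y$. They descend to $\widetilde B$, so they are constant. Thus $\tau$ is $\Lambda_0$-invariant along almost every $N_y$, and hence everywhere. It descends to a bounded Bogomolov system on $N/\Lambda_0$.

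\step{Conclusion.}
Write $\Lambda=(\Lambda\cap V_0)\oplus\Lambda_1$. The manifold $X'=N/(\Lambda_0\oplus\Lambda_1)$ is a finite \'etale cover of $X$, so it is special. It has a fibration
\[
\alpha':X'\longrightarrow V/(\Lambda_0\oplus\Lambda_1)\longrightarrow(V/V_0)/\Lambda_1
\]
onto a torus of dimension less than $\dim A$, and $X'_{\alpha'}=N/\Lambda_0$. This contradicts the induction hypothesis.
\end{proof}

The next proof reduces to the triviality of the double dual of a direct image. For projective manifolds this is known \cite{CP17,HPS18}, and our argument follows the same circle of ideas.

\begin{proof}[Proof of Theorem \ref{zero}]
Taking powers of the forms, we may assume that $mK_G$ has a section $s\ne0$. By Theorem \ref{wang}, $\beta:G\to B$ is a fibration whose general fibre has Kodaira dimension zero. So $\cE=\beta_*(mK_G)$ has rank one. Its double dual is $\cO_B(D)$, where $D\ge0$ is the divisor defined by $s$.

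Suppose first that $D=0$. Every $m$-canonical form on $G_\beta$ is then $(g\circ\tilde\beta)s$, with $g$ holomorphic on $\widetilde B$. If the form is bounded, then $g$ is bounded over every compact set of points on whose fibres $s$ is not identically zero. By Lemma \ref{L}, $g$ is constant. It remains to exclude $D\ne0$.

Let $e$ be a local generator of $\cO_B(D)$. By (D2) we have $\|e\|^2=\exp(-\phi)$ with $\phi$ plurisubharmonic. As a meromorphic $m$-canonical form on $G$, $e$ has poles only along the finitely many prime divisors $E_i$ whose images have codimension at least two. Let $x_i$ be a local equation of $E_i$. Let $\nu_i$ be the generic Lelong number of $\phi\circ\beta$ along $E_i$. This is the largest number such that $\phi\circ\beta\le\nu_i\log|x_i|^2+O(1)$ near a generic point of $E_i$. We claim that
\begin{equation}\label{ord}
\operatorname{ord}_{E_i}(e)+\nu_i\ge1 .
\end{equation}

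Since $\cE$ has rank one, the relative volume form $\mu$ of the appendix satisfies $\mu^m=|e|^2\exp(\phi\circ\beta)$. Choose a smooth projective modification $B'\to B$ on which the preimage of $\bigcup\beta(E_i)$ is a divisor. Its Jacobian vanishes on that divisor. Apply (D1) to a holomorphic model of $G\mero B'$. We get $\mu\wedge\beta^*dV_B=O(|x_i|^2)$ near a generic point of $E_i$, which proves \eqref{ord}.

If $D\ne0$, there is a quotient $p:B\to B_1$ with connected fibres, onto an abelian variety of positive dimension, such that $D=p^*D_1$ with $D_1$ ample. The weight $\phi$ descends to $\cO(D_1)$, because plurisubharmonic functions are constant on the fibres of $p$. Let $\phi_0$ be a smooth weight on $\cO(D_1)$ with positive curvature. Fix $0<\eta<1$ such that $\eta\nu_i<1$ for all $i$, and put $\phi_\eta=(1-\eta)\phi+\eta\phi_0$.

The curvature of $\phi_\eta$ dominates a K\"ahler form. For large $k$, H\"ormander's estimates \cite{De12} give sections $g$ of $kD_1$ with
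\[
\int_{B_1}|g|^2\exp(-k\phi_\eta)\,dV<\infty
\]
and with any prescribed $1$-jet at a point where $\phi_\eta$ has Lelong number zero. Such sections form a space of dimension at least two.

Let $\omega$ be a K\"ahler form on $G$. The smooth fibres of $\beta$ have constant volume, so the same function is integrable on $G$ against $\beta^*dV_B\wedge\omega^{\dim G-\dim B}$. Near a generic point of $E_i$, this form is comparable to $|x_i|^{2c_i}$ times a volume form, with $c_i$ independent of $k$. Hence
\[
\operatorname{ord}_{E_i}(g)\ge k(1-\eta)\nu_i-c_i-1 .
\]
With \eqref{ord} we obtain
\[
\operatorname{ord}_{E_i}(ge^k)\ge k(1-\eta\nu_i)-c_i-1\ge0
\]
for large $k$. The forms $ge^k$ are thus holomorphic on $G$. So $h^0(G,kmK_G)\ge2$, which contradicts $\kappa(G)=0$.
\end{proof}

For Theorem \ref{affine} we need an elementary substitute for the second main theorem. We write $\mean{\,\cdot\,}$ for the mean over the ball $B_r\subset\CC^n$ of radius $r$ centred at $0$. In the rest of this section, $K$ denotes constants independent of $r$ and $\delta$.

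\begin{lem}\label{prox}
Let $\chi\ge0$ be a function on $\CC^n$ which is periodic under a lattice, with $e^\chi$ locally integrable. Let $w:\CC^n\to\CC^n$ be holomorphic, with Jacobian determinant $J$ such that $J(0)\neq0$. For $r\ge1$ and $0<\delta\le1$, put $D=\delta^{-1}(2+\sup_{B_{r+\delta}}|w|)$. Then
\[
\mean{\chi\circ w}\le K\log(rD).
\]
\end{lem}

\begin{proof}
Cauchy's estimates give $|dw|\le KD$ and $|d^2w|\le KD^2$ on $B_{r+\delta/2}$. Let $0<\eta\le1$, and let $z\in B_r$ satisfy $|J(z)|\ge\eta$. Then $|dw(z)^{-1}|\le KD^{n-1}/\eta$. So $w$ is injective on the ball of centre $z$ and radius $\eta/(KD^{n+1})$. It follows that $w$ takes each value at most $K(rD^{n+1}/\eta)^{2n}$ times on $B_r\cap\{|J|\ge\eta\}$.

The image $w(B_r)$ lies in $B_D$, and $\int_{B_D}e^\chi\le KD^{2n}$. The change of variables formula therefore gives
\[
\int_{B_r\cap\{|J|\ge\eta\}}e^{\chi\circ w}|J|^2\le(rD)^K\eta^{-2n}.
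\]
Put $J_0=\min(1,|J|)$. Summing over the sets $\{2^{-l-1}<J_0\le2^{-l}\}$, $l\ge0$, we obtain
\[
\mean{e^{\chi\circ w}J_0^{2n+3}}\le(rD)^K .
\]
By concavity of the logarithm,
\[
\mean{\chi\circ w}\le K\log(rD)+(2n+3)\mean{\log^+|J|-\log|J|}.
\]
Finally, $\log^+|J|\le K\log D$ on $B_r$, and $\mean{\log|J|}\ge\log|J(0)|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{affine}]
We may assume $\psi,\psi'\le0$. The forms $\theta$ and $\theta'$ are semipositive, being the averages of $\Theta$ and $\Theta'$. Write $\theta=\ddc Q$ with $Q$ a Hermitian form. Write $V'=V_1\oplus\ker\theta'$ and $u=(u_1,u_2)$, and choose the norm on $V_1$ so that $u^*\theta'=\ddc|u_1|^2$.

On each coset of $\ker\theta'$, the function $\psi'$ is plurisubharmonic and bounded above, or identically $-\infty$. It is therefore constant there. Let $w=(u_1,\ell)$, where $\ell$ is the differential of $u_2$ at $0$. Then $\psi'\circ w=\psi'\circ u$, and $dw(0)$ is invertible.

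The hypothesis $u^*\Theta'=\Theta$ says that
\[
H=|u_1|^2+\psi'\circ w-Q-\psi
\]
agrees almost everywhere with a pluriharmonic function. So $\mean H$ is independent of $r$. By Skoda's theorem, $e^{-\varepsilon\psi'}$ is locally integrable for some $\varepsilon>0$. Put $S(r)=1+\mean{|u_1|^2}$. Lemma \ref{prox}, applied to $\chi=-\varepsilon\psi'$, gives
\[
S(r)\le Kr^2+K\log(rD).
\]
The mean value inequality gives
\[
D\le K\delta^{-1}(r/\delta)^n\big(S(r+2\delta)^{1/2}+r\big).
\]

The function $S$ is continuous and non-decreasing. By Borel's growth lemma, $S(r+1/S(r))\le2S(r)$ for all $r$ outside a set of finite measure. For such $r$, the choice $\delta=1/(2S(r))$ yields
\[
S(r)\le Kr^2+K\log S(r).
\]
Hence $S(r)=O(r^2)$ along a sequence $r\to\infty$. The homogeneous parts of $u_1$ are orthogonal on balls, so $u_1$ is affine.

Now $w$ is an affine isomorphism. The means of $\psi'\circ w-\psi$ over unit balls are therefore uniformly bounded. Averaging the definition of $H$ over unit balls shows that $H-|u_1|^2+Q$ is bounded. Thus $H$ is harmonic with quadratic growth, so it is a polynomial. Then $\psi'\circ u-\psi=H-|u_1|^2+Q$ is a bounded polynomial, hence a constant.
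\end{proof}

\section{Hyperbolic analogues}

Campana conjectures that the Kobayashi pseudometric of $X$ vanishes along the fibres of the core and is generically non-degenerate transversally to them. This conjecture motivated Question (i) in \cite{CC16}. Theorem \ref{A} establishes its expected consequence for non-degenerate maps.

Corollary \ref{const} also gives a function-theoretic description of the core. The dimension of $C(X)$ is the largest rank of a bounded Bogomolov system on $\widetilde X$, and $X$ is special exactly when there is no such system.

We do not prove the conjecture itself. Proposition \ref{schwarz} requires maps of rank $\dim C(Y)$, and it says nothing about a single entire curve when $\dim C(Y)\ge2$. In particular, our method does not settle the question of Rousseau recorded in \cite[\S6]{CC16}: whether the existence of a Zariski dense entire curve depends only on the universal cover.

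\appendix
\section{Summary of the results used}

\subsection{Orbifold bases and the core}
Let $f:X\to Z$ be a holomorphic fibration of compact K\"ahler manifolds. For a prime divisor $D\subset Z$, let $m(D)$ be the least multiplicity in $f^*D$ of a component dominating $D$. The orbifold divisor of $f$ is
\[
\Delta(f)=\sum_D\Big(1-\frac1{m(D)}\Big)D .
\]
Let $L_f$ be the saturation of $f^*K_Z$ in $\Omega_X^{\dim Z}$. The spaces $H^0(X,mL_f)$ do not depend on the bimeromorphic model. The fibration is \emph{of general type} if $\kappa(L_f)=\dim Z$; here we allow $Z$ to be a point. The following results are from \cite{C04}. For the Albanese map see also \cite[Theorem 1.2]{C21}.

\begin{enumerate}[(C1)]
\item Being special is preserved by bimeromorphic maps and by finite \'etale covers. Manifolds of Kodaira dimension zero are special. The Albanese map of a special manifold is a fibration.
\item We have $\kappa(L_f)\le\kappa(K_Z+\Delta(f))$. Every fibration has a \emph{neat} model, which can be chosen to dominate any given model. On it, $\Delta(f)$ has simple normal crossing support, and $f^*$ identifies $H^0(Z,m(K_Z+\Delta(f)))$ with $H^0(X,mL_f)$ for sufficiently divisible $m$.
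\item The core is a fibration of general type with special general fibres. Every fibration $X\to A$ factors through a \emph{relative core} $X\mero Z\to A$, which induces the core on the general fibre of $X\to A$.
\item If $f$ is of general type with general fibre $F$, then $\kappa(X)=\kappa(F)+\dim Z$.
\end{enumerate}

The second part of the next lemma is \cite[Lemme 5.3]{CC16}.

\begin{lem}\label{mult}
Let $f:X\to Z$ be a holomorphic fibration.
\begin{enumerate}
\item The map $f$ has local sections near every point outside the union of the support of $\Delta(f)$ and an analytic set of codimension at least two.
\item If $Z\to A$ is a holomorphic fibration and $a\in A$ is general, then the restriction $f_a:X_a\to Z_a$ satisfies $\Delta(f_a)\le\Delta(f)|_{Z_a}$.
\end{enumerate}
\end{lem}

\begin{proof}
The image of the locus where $f$ is submersive is constructible and dense. If $m(D)=1$, then $f$ is submersive at the generic point of a component of multiplicity one dominating $D$. This proves (1).

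For general $a$, the analytic set in (1) meets $Z_a$ in codimension at least two. So $\Delta(f_a)$ is supported in $\Delta(f)|_{Z_a}$. Let $E$ be a component of $f^*D$ of multiplicity $m(D)$ which dominates $D$. For general $a$, the divisors $E\cap X_a$ and $D\cap Z_a$ are reduced, and each component of the second is dominated by a component of the first. This proves (2).
\end{proof}

\subsection{Metrics on direct images}
Let $f:X\to Z$ be as above, and suppose that $\cE=f_*(mK_{X/Z})\ne0$. For $z$ in a dense Zariski open set, the fibre of $\cE$ at $z$ is $H^0(X_z,mK_{X_z})$. Put
\[
\mu_z=\sup\Big\{|s|^{2/m}: s\in\cE_z,\ \int_{X_z}|s|^{2/m}\le1\Big\},\qquad
\|s\|^2=\int_{X_z}|s|^2\mu_z^{1-m}.
\]
The second formula defines the \emph{canonical metric} of $\cE$. The following facts are due to \cite{BP08,PT18,HPS18} in the projective case, and to \cite{Cao17} and \cite[Theorem B]{W21} in the K\"ahler case.

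\begin{enumerate}[(D1)]
\item If $dV_Z$ is a smooth volume form on $Z$, then $\mu\wedge f^*dV_Z$ is bounded above by a smooth volume form on $X$.
\item The canonical metric is semipositively curved: $\log\|\xi\|$ is plurisubharmonic for every local section $\xi$ of $\cE^*$. The same then holds for the exterior powers of $\cE^*$, by local regularisation \cite{R15}. In particular, $\det\cE$ has a positive curvature current $\theta+\ddc\psi$, with $\theta$ smooth.
\item For $s\in H^0(Z,\cE)$, the function $\|s\|^2e^\psi$ is bounded.
\end{enumerate}

Here (D3) follows from (D2). Where $\cE$ is locally free, contract $s$ with a local generator of $\det\cE^*$. This gives a section of an exterior power of $\cE^*$, so $\log\|s\|^2+\psi$ is $\theta$-plurisubharmonic there. This function extends across the remaining set, which has codimension at least two. It is therefore bounded above on $Z$.

\end{document}
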